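# Three-dimensional Kreweras walks are not D-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the excursion series of the three-dimensional Kreweras walk is not D-finite, although the group of the walk is finite. More generally, we determine the four-element posets $P$ for which the number of linear extensions of $P\times[n]$ is P-recursive. The proof constructs a complete asymptotic expansion with polyharmonic coefficients and shows that every power of $\log n$ occurs in it. We also prove that, in every dimension $d\ge3$, an orthant model with an infinite irreducible reflection group is not D-finite.

## 1. Introduction

### Previous results

A small-step quadrant model is D-finite exactly when its group is finite, as conjectured in [BM]. Bostan, Bousquet-Mélou, Kauers and Melczer [BBKM] asked whether this persists in the octant. They found 19 models with finite group that they could not decide, and [BKY] extended the list to 170. The best known is the 3D Kreweras model, with steps $(-1,0,0)$, $(0,-1,0)$, $(0,0,-1)$, $(1,1,1)$.

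By [DW, BPRT], its excursions grow like $4^nn^{-\mu-1}$, where $\mu^2-\frac14$ is the first Dirichlet eigenvalue of the spherical triangle with all angles $2\pi/3$. Irrationality of $\mu$ would imply non-D-finiteness, as in [BRS]. The number $\mu$ is known to 100 digits [DS] and has been described by a transcendental equation [Bi], but its rationality is open. The same obstacle blocks Ekhad and Zeilberger's challenge on solid Young tableaux of shape $(2,1,1)\times[n]$; see [EZ] and [Pa, §8]. The non-D-finiteness proofs in [DHW, BPRT] concern models that reduce to, or factor through, planar ones.

Complete expansions with polyharmonic coefficients were proposed in [CFR]. They are known in dimension one [DTW], for orbit-summable models [Ne], and for certain quadrant models solved by theta functions [ENR], where logarithms were first observed.

### New results

Let $P$ be a poset on $\{0,1,2,3\}$. Let $s_0,\dots,s_3$ be the orthogonal projections of the unit vectors of $\mathbb R^4$ onto $\{\sum x_i=0\}$, and let $\Lambda$ be the lattice they generate. In this hyperplane put
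$$C=\{x:\ x_i>x_j\text{ whenever } i\succ j\}.$$
Let $q_n(x,y)$ count the $n$-step walks in $C$ from $x$ to $y$ with steps $s_i$.

There is a point $x^\circ\in\Lambda$ with $x_i^\circ-x_j^\circ=1$ whenever $i$ covers $j$. Then $q_{4n}(x^\circ,x^\circ)$ is the number $e(P\times[n])$ of linear extensions of $P\times[n]$. For $0\succ1,2,3$, the coordinates $x_0-x_i-1$ identify these walks with 3D Kreweras excursions.

**Theorem 1.** *For a four-element poset $P$, the sequence $e(P\times[n])$ is P-recursive if and only if $P$ is a chain or is disconnected. In particular:*

* *the excursion series of the 3D Kreweras model is not D-finite, so neither is its complete generating function;*
* *the numbers of solid standard Young tableaux of shapes $(2,1,1)\times[n]$ and $(2,2)\times[n]$ are not P-recursive.*

This follows from a complete expansion. Let $\mu^2-\frac14$ be the first Dirichlet eigenvalue of $C\cap S^2$. Let $Lu(x)=2\sum_i(u(x+s_i)-u(x))$, with zero boundary values on $\partial C$. A function is *polyharmonic* if a power of $L$ annihilates it.

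**Theorem 2.** *Let $P$ be connected and not a chain, and fix $x,y\in C\cap\Lambda$. As $n\to\infty$ in the residue class modulo 4 allowed by $x,y$,*
$$q_n(x,y)\sim\frac{4^n}{n^{\mu+1}}\sum_{a\ge0}\ \sum_{0\le m\le a}v_{a,m}(x,y)\frac{(\log n)^m}{n^a}.$$
*Here $m$ is an integer, $a$ runs through a real sequence tending to infinity, and each $v_{a,m}(\cdot,y)$ is polyharmonic. For every integer $m\ge0$,*
$$v_{m,m}(x,y)=c_mV(x)V^*(y),\qquad c_m\ne0,$$
*where $V$ and $V^*$ are positive harmonic functions for the walk and its reverse, and $c_m$ is given by (11).*

So a finite group is not sufficient for D-finiteness. Our last theorem concerns necessity.

Take a finite set of steps in $\mathbb Z^d$, of any size and with positive weights, not contained in a closed half-space. After rescaling the variables of the generating function (Cramér's transform), the weights form a centred probability law with covariance $\Sigma$. As in [GHR], let $H$ be the group generated by the $\Sigma^{-1}$-orthogonal reflections in the coordinate hyperplanes.

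**Theorem 3.** *Let $d\ge3$. Assume that no permutation of the coordinates makes $\Sigma$ block diagonal, and that some walk in $\mathbb N^d$ joins $0$ to a point with positive coordinates. If $H$ is infinite, then the series $Q(x_1,\dots,x_d;t)$, counting walks in $\mathbb N^d$ from $0$ by endpoint and length, is not D-finite.*

The mechanism behind Theorem 2 is as follows. To second order, the lattice corrections to the Laplacian can be conjugated away except along edges of angle $2\pi/3$. There they leave an effective potential proportional to $r^{-4}$. Such potentials produce logarithms in scattering theory [OSR], and here they produce every power of the logarithm. No arithmetic information about $\mu$ is needed.

## 2. The cone and its function spaces

In §§2–6, $P$ is connected and not a chain. Thus $\Omega=C\cap S^2$ is a convex spherical polygon. A step from $C\cap\Lambda$ lands in $\bar C$. All lattice functions vanish on the boundary.

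### Edges

An edge of $C$ corresponds to a splitting of $P$ into a connected upper part and a connected lower part. Its angle is $\pi/2$ for two pairs, $\pi/3$ if one part is a three-element chain, and $2\pi/3$ otherwise. Call edges of angle $2\pi/3$ *singular*.

Give a singular edge the sign $\varepsilon'\varepsilon''$. Here $\varepsilon'=1$ if the singleton is the upper part, and $\varepsilon''=1$ if the triple has two maximal elements. Otherwise the respective sign is $-1$. Duality preserves the product. Up to duality the cases are:

| Poset | Singular edges | Sign of each |
|---|---|---|
| $a\succ b,c,d$ | 3 | $+$ |
| $a\succ b\succ c$ and $a\succ d$ | 1 | $+$ |
| $a\succ\{b,c\}\succ d$ | 2 | $+$ |
| $a\succ b\succ\{c,d\}$ | 1 | $-$ |
| $a\succ b\prec c\succ d$ | 2 | $-$ |
| $\{a,b\}\succ\{c,d\}$ | 4 | $-$ |

So singular edges exist, and **all have the same sign** $\varepsilon$.

At a singular edge, relabel so that the singleton is $0$, and write $s_i=\sigma_i-s_0/3$ for $i=1,2,3$. Then $\sigma_i\perp s_0$ and $|\sigma_i|^2=2/3$. Let $z>0$ be the coordinate along the edge, so that $x_0=\varepsilon'\frac{\sqrt3}2z$. In the transverse plane use $w=\rho e^{i\theta}$. The cross-section is the wedge $W=\{0<\theta<2\pi/3\}$, whose sides point along two of the vectors $\varepsilon''\sigma_i$.

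Put $L'h(w)=2\sum_{i=1}^3(h(w+\sigma_i)-h(w))$. For $p\ge0$, and $k$ positive or odd, put
$$m_{k,p}=\frac{\operatorname{Im}(w^{3k/2+p}\bar w^p)}{4^p\,p!\,\Gamma(3k/2+p+1)}.$$
Then $\Delta_wm_{k,p}=m_{k,p-1}$, where $m_{k,-1}=0$.

### Regular functions

Let $\phi_j$ be real orthonormal Dirichlet eigenfunctions of $-\Delta_\Omega$, with eigenvalues $\mu_j^2-\frac14$ in increasing order and $\phi_1>0$. Put $\mu=\mu_1$ and $\nu=\mu-\frac12$. Since $C$ is strictly contained in $W\times\mathbb R$, domain monotonicity gives $\nu>3/2$. Hence
$$\mu>2.\tag{1}$$

Let $\mathcal D=\bigcap_N\operatorname{Dom}(\Delta_\Omega^N)$. A function is *regular* if it is a smooth function of $r=|x|$ with values in $\mathcal D$. We write $\|U\|_r$ for the supremum over $[r/2,2r]$ of finitely many norms $\|(r\partial_r)^i\Delta_\Omega^jU\|_{L^2(\Omega)}$. Their number may change between estimates. An $O$-bound on a regular function refers to all these seminorms.

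Call a function *odd-smooth* if, away from the apex and the singular edges, it extends smoothly by odd reflection in the facets. We use the standard corner regularity theorem [Ko]. It says here that $U$ is regular exactly when it is odd-smooth and has, at each singular edge, a termwise differentiable expansion
$$U\sim\sum_{k\ge1,\ p\ge0}c_{k,p}(z)\,m_{k,p}(w)\qquad(\rho\to0).\tag{2}$$
The coefficients and remainders are controlled by $\|U\|_r$.

Polynomials in $z,\partial_z,\rho\partial_\rho,\Delta_w$ preserve the form (2). We call these operators *good*.

Let $\vartheta$ be the angular distance to a singular edge $e$. Define $\gamma_e(U)$, a function of $r$, as the coefficient of $\vartheta^{3/2}\sin(3\theta/2)$ in $U$. The first sine coefficient of $\phi_1$ is positive and is a multiple of the Legendre function $\mathsf P_\nu^{-3/2}(\cos\vartheta)$. Therefore
$$\gamma_e(\phi_1)>0.\tag{3}$$

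Let $\mathcal H_b$ consist of the finite sums of terms $r^b(\log r)^l\phi$ with $\phi\in\mathcal D$. These terms have *degree* $b$. The map $\Delta:\mathcal H_b\to\mathcal H_{b-2}$ is onto. Its kernel is spanned by the $r^b\phi_j$ with $b=-\frac12\pm\mu_j$. We call these values of $b$ the *roots*. The same definitions apply to $W$, where the roots are $\pm3j/2$ and $\nu=3/2$.

**Lemma 4.** *Let $U$ be regular and polynomially bounded as $r\to\infty$, or as $r\to0$. If $\Delta U=O(r^{\beta-2})$ and $\beta$ is not a root, then $U$ is a finite sum of homogeneous harmonic functions plus $O(r^\beta)$.*

*Proof.* In the variable $\log r$, the $j$th mode, multiplied by $r^{1/2}$ in dimension three, solves an equation $y''-\mu_j^2y=f_j$. Since $\beta$ has positive distance from the roots, variation of constants gives a particular solution that is $O(r^\beta)$. The remainder is harmonic and polynomially bounded. After finitely many of its modes are removed, it too is $O(r^\beta)$. ∎

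An *outer function* is a regular function that is $O(r^{-\infty})$ at infinity and has, at $0$, an expansion in the spaces $\mathcal H_b$ with $b\to+\infty$. Using modified Bessel functions, put
$$\mathsf i_j=r^{-1/2}I_{\mu_j}(r)\phi_j,\qquad \mathsf k_j=r^{-1/2}K_{\mu_j}(r)\phi_j.$$

**Lemma 5.** *The outer solutions of $\Delta U=U$ are the finite combinations of the $\mathsf k_j$. If $0<b\le1$ and $F$ is outer with degrees $\ge b-2$, then $(1-\Delta)U=F$ has an outer solution with degrees $\ge b$.*

*Proof.* The first claim is separation of variables.

For the second, Hardy's inequality puts every $\Delta_\Omega^NF$ in $H^{-1}(C)$. The $H_0^1$ solution is therefore regular and is $O(r^{-1/2})$ at $0$. The energy estimate with polynomial weights gives rapid decay at infinity. Apply Lemma 4 repeatedly to $\Delta U=U-F$, subtracting homogeneous particular solutions. This gives the expansion at $0$. A lowest term of degree less than $b$ would be harmonic, but $[-\frac12,1]$ contains no root. ∎

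## 3. Two discrete lemmas

In this section $(K,L)$ stands for $(C,L)$ or $(W,L')$.

**Lemma 6.** *(a) If $Lu\le0$ and $u\ge-O(r^b)$ with $b<\nu$, then $u\ge0$. In particular, a harmonic function that is $O(r^b)$ vanishes.*

*(b) If $f=O(r^{-\infty})$, then $Lu=f$ has a unique solution $u=O(r^{-1})$.*

*Proof.* Let $-1\le\beta<\nu$, and let $\psi$ be the first eigenfunction of a slightly larger cone. On $\bar K$ we have $\psi\asymp1$ and $\Delta(r^\beta\psi)\le-cr^{\beta-2}$. Translate this function by a long vector of $K$. Taylor's formula gives $\Phi\asymp(1+r)^\beta$ with $L\Phi\le-c(1+r)^{\beta-2}$.

For (a), take $\beta>\max(b,0)$, apply the minimum principle to $u+\delta\Phi$, and let $\delta\to0$. For (b), take $\beta=-1$. The Green potential of $|f|$ is then $O(\Phi)$. ∎

**Lemma 7.** *There is $\delta>0$ with the following property. If $u=O(r^b)$ and $Lu=O(r^{-\infty})$, then $u$ is a finite sum of homogeneous Dirichlet $\Delta$-harmonic functions plus $O(r^{b-\delta})$.*

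*Proof.* Work in $r\asymp M$ and divide $u$ by $M^b$. The operator $L$ generates a walk whose coordinates, before projection, are independent Poisson processes. In time $t$ it moves a distance $h'$ with probability $O(t/h'^2)$.

Started at distance $h$ from a facet, the walk survives to time $t$ with probability $O(h/\sqrt t)$, because $x_i-x_j$ is a simple random walk. Optional stopping and optimization in $t$ give $u=O((h/M)^{2/3})$ at such a point.

Two walks started at distance $h$ can be coupled coordinatewise by time $t$, except with probability $O(h/\sqrt t)$. At distance $\ge h'$ from $\partial K$ this gives $u(x)-u(x')=O((h/h')^{2/3})$. Take $h'=\sqrt{hM}$ and combine the two bounds. After rescaling by $M$, the function $u$, extended by zero on $\partial K$, is uniformly $\frac13$-Hölder.

Extend it to a Hölder function on $\bar K$. Let $H_M$ be $\Delta$-harmonic on $K\cap\{M/8<r<8M\}$ with these boundary values. The domain is Lipschitz, so $H_M$ is uniformly $\alpha$-Hölder after rescaling, for some $\alpha\in(0,\frac13]$.

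Within distance $M^{3/4}$ of the boundary, $u-H_M=O(M^{-\alpha/4})$. Elsewhere $LH_M=O(M^{-9/4})$, and the expected exit time is $O(M^2)$. Thus $u-H_M=O(M^{-\alpha/4})$ at all lattice points of the domain.

Undo the normalization and take $M=2^j$. By Hölder continuity, $H_M-H_{2M}=O(M^{b-\alpha/4})$ throughout the overlap. By harmonicity this holds in all seminorms on a smaller annulus. A radial partition of unity glues the $H_M$ into a regular function $U$ with $u-U=O(r^{b-\alpha/4})$ and $\Delta U=O(r^{b-2-\alpha/4})$. Lemma 4 gives the claim with $\delta=\alpha/8$. ∎

## 4. Reduction to a continuous problem

An operator has *degree* $-n$ if it is a finite sum $r^{-n}\sum_ib_i(r\partial_r)^i$, with each $b_i$ acting on the angular variables. Series of operators are formal and graded by degree.

Put $\partial_i=s_i\cdot\nabla$ and $p_k=\sum_{i=0}^3\partial_i^k$. Then $p_1=0$ and $p_2=\Delta$, and the Taylor series of $L$ is
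$$\hat L=\Delta+\tfrac13p_3+\tfrac1{12}p_4+\cdots.$$
Define $p_k'$ and $\hat L'$ in the same way from the $\sigma_i$. Set
$$Y=\tfrac16\sum_{i=0}^3x_i\partial_i^2,\qquad Y'=\tfrac16\sum_{i=1}^3(\sigma_i\cdot x)(\sigma_i\cdot\nabla)^2.$$
These operators are invariant under $S_4$ and $S_3$ respectively, so they preserve odd-smoothness on $C$ and on $W$ respectively.

From $[\partial_i,x_j]=\delta_{ij}-\frac14$ we get $[Y,\Delta]=-\frac13p_3$ and $[Y,p_3]=-\frac12p_4+\frac18\Delta^2$. Hence
$$e^Y\hat Le^{-Y}=\Delta+\tfrac1{48}\Delta^2+(\text{degree}\le-5).\tag{4}$$

Any series of homogeneous terms with degrees tending to $-\infty$ can be *realized* as the expansion of a lattice function: truncate it at an order that tends to infinity slowly enough with the radius.

**Lemma 8.** *There is a series $A=1+A_1+A_2+\cdots$ of operators on the odd-smooth functions of $W$, with $A_n$ of degree $-n$, such that:*

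1. *$\hat L'A=A\Delta_w$.*
2. *$e^{Y'}A=1+(\text{a good operator of degree }-2)+(\text{degree}\le-3)$.*
3. *For $k\ge1$ and $p\ge0$ there are lattice functions $h_{k,p}\sim Am_{k,p}$ as $\rho\to\infty$, with $L'h_{k,p}=h_{k,p-1}$ and $h_{k,-1}=0$.*

*Proof.* Suppose that the first correction to $\Delta_w$ is $f(\nabla)$, where $f$ is an $S_3$-invariant form of degree $n\ge3$. In Cartesian coordinates put $Y_f=\frac1{2n}\sum_jw_j(\partial_jf)(\nabla)$. Euler's identity gives $[\Delta_w,Y_f]=f(\nabla)$. So conjugation by $e^{Y_f}$ removes $f(\nabla)$, and it preserves invariance and constant coefficients.

Iterating gives an invariant series $A'$ of differential operators with polynomial coefficients, satisfying (1). The first $Y_f$ is $Y'$. The second is a multiple of $\rho\partial_\rho\Delta_w$, because every invariant quartic is radial. So $A'$ also satisfies (2).

For even $k$, $A'm_{k,p}$ is an antisymmetric polynomial. We take it as $h_{k,p}$.

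For odd $k$, we construct functions symmetric about the bisector of $W$, with
$$h_{k,p}\sim A'\Big(m_{k,p}+\sum_{q\le p}\ \sum_{l\ge1\text{ odd}}t_{k,l,q}\,m_{-l,p-q}\Big)$$
for suitable constants $t_{k,l,q}$. Use induction on $p$. Realize the right side, without the terms $q=p$, by a symmetric function $h$. Then $L'h-h_{k,p-1}=O(\rho^{-\infty})$. Lemma 6(b) removes this error by a symmetric decaying correction.

Apply Lemma 7 repeatedly to that correction. Each time, subtract a symmetric realization of $A'$ applied to the harmonic terms found. Its expansion is therefore $A'\sum_lt_{k,l,p}m_{-l,0}$, with only odd $l$ by symmetry. This completes the induction.

For odd $k,l\ge1$, let $S_{k,l}$ annihilate every sine mode except the $k$th, and for real $f$ let
$$S_{k,l}\big(f(\rho)\sin\tfrac{3k\theta}2\big)=\operatorname{Im}\,\partial_w^{3(k+l)/2}\big(f(\rho)e^{3ik\theta/2}\big).$$
This operator commutes with $\Delta_w$ and sends $m_{k,p}$ to $m_{-l,p}$. Put
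$$A=A'\Big(1+\sum t_{k,l,q}\Delta_w^qS_{k,l}\Big).$$
The added terms have integer degrees $\le-3$, with finitely many in each degree. All three properties follow. ∎

Below, $\langle\cdot,\cdot\rangle$ is the pairing on $\Omega$. The operator $\Delta_k=r^{-5/2}((r\partial_r)^2-\mu_k^2)r^{1/2}$ is the Laplacian on the $k$th mode.

**Proposition 9.** *There is a series $B=\sum_{n\ge0}B_n$ of operators preserving regular functions, with $B_n$ of degree $-2-n$, $B_0=\Delta$ and $B_1=0$. There are linear maps $\mathcal S_N$ from regular functions to lattice functions such that, for $M\ge N\ge1$ and large $r$,*
$$\begin{aligned}
\mathcal S_NU-U&=O(r^{-1/2}\|U\|_r),\\
\mathcal S_MU-\mathcal S_NU&=O(r^{-N/2}\|U\|_r),\\
L\mathcal S_NU-\mathcal S_N\textstyle\sum_{n<N}B_nU&=O(r^{-N/2}\|U\|_r).
\end{aligned}\tag{5}$$
*Off the singular edges, $B_2=\frac1{48}\Delta^2+[\Delta,T]$, where $T$ has degree $-2$ and, for regular $U$,*
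$$\langle\Delta TU,\phi_k\rangle=\Delta_k\langle TU,\phi_k\rangle+\varepsilon\frac{\pi\sqrt2}{288}\,r^{-4}\sum_e\gamma_e(U)\gamma_e(\phi_k).\tag{6}$$

*Proof.* **The operators.** For each singular edge choose a cutoff $\chi_e(\rho/z)$, equal to $1$ near $e$ and supported in a thin cone around $e$. Let $A^e$ be the series of Lemma 8 for that edge. Put
$$\mathbf A=1+\sum_e\chi_e(A^e-1),\qquad \tilde B=\mathbf A^{-1}\hat L\mathbf A.$$
These series preserve odd-smoothness. If $\tau$ denotes the shift by $-s_0/3$, then
$$L=\tau L'+2(\tau^{-3}+3\tau-4).\tag{7}$$
Near $e$, the series $\tilde B$ is thus the Taylor series of (7) with $L'$ replaced by $\Delta_w$. Its terms are good, so $\tilde B$ preserves regular functions.

**Sampling.** Let $\rho$ be the distance to the nearest singular edge. For large $r$ define
$$\tilde{\mathcal S}_NU=\begin{cases}\sum_{n<N}\mathbf A_nU,&\rho\ge r^{1/2},\\[2pt] \sum_{3k/2+2p<N}c_{k,p}(z)h_{k,p}(w),&\rho<r^{1/2},\end{cases}$$
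with $c_{k,p}$ from (2). Set $\tilde{\mathcal S}_NU=0$ for bounded $r$.

Normalize $\|U\|_r\le1$ and write $d=3k/2+2p$. Then:

* the $j$th derivatives of $\mathbf A_nU$ are $O(\rho^{-n-j})$;
* $\partial_z^jc_{k,p}=O(r^{-d-j})$ and $h_{k,p}=O((1+\rho)^d)$;
* the remainder in (2) after the terms $d<N$ is $O((\rho/r)^N)$;
* $h_{k,p}-\sum_{n<N}A_nm_{k,p}=O(\rho^{d-N})$.

So the two formulas agree up to $O(r^{-N/2})$ where $\rho\asymp r^{1/2}$, and the first two lines of (5) hold for $\tilde{\mathcal S}_N$. The third line, with $\tilde B$, follows from Taylor's formula in the first region. In the second region it follows from (7), from $L'h_{k,p}=h_{k,p-1}$, and from Taylor's formula in $z$.

**The first two corrections.** Write $e^Y\mathbf A=1+T_1+T_2+\cdots$. At a singular edge, substituting $s_i=\sigma_i-s_0/3$ gives $Y=Y'+Z$, where
$$Z=-\tfrac19\rho\partial_\rho\,\partial_0-\tfrac1{18}x_0\Delta_w+\tfrac4{27}x_0\partial_0^2$$
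is good. We have $e^{Y'+Z}e^{-Y'}=1+Z+\frac12Z^2+\frac12[Y',Z]+\cdots$. Also $[Y',\rho\partial_\rho]=Y'$ and $[Y',\Delta_w]=-\frac13p_3'$. By Lemma 8(2), near the edge,
$$T_1=Z,\qquad T_2=\tfrac1{108}x_0p_3'-\tfrac1{18}Y'\partial_0+\text{good}.$$

In particular $T_1$ preserves regular functions. Put
$$B=(1-T_1)^{-1}\tilde B(1-T_1),\qquad\mathcal S_N=\tilde{\mathcal S}_N(1-T_1),\qquad T=T_2-T_1^2.$$
Then (5) holds. The series $e^Y\mathbf A(1-T_1)=1+T+\cdots$ intertwines $B$ with (4). Comparing degrees gives $B_1=0$ and the stated $B_2$.

Finally, $p_3'=3\varepsilon''(2/3)^{3/2}(\partial_w^3+\partial_{\bar w}^3)$, and
$$(\partial_w^3+\partial_{\bar w}^3)\operatorname{Im}w^{3/2}=\tfrac38\rho^{-3/2}\sin\tfrac{3\theta}2.$$
Since $x_0=\varepsilon'\frac{\sqrt3}2z$, we obtain
$$TU=\varepsilon\frac{\sqrt2}{288}\,r^{-2}\gamma_e(U)\,\vartheta^{-3/2}\sin\tfrac{3\theta}2+O(\vartheta^{1/2}).$$
Apply Green's formula on $\Omega$ with small discs around the singular vertices removed. The pair $\vartheta^{\mp3/2}\sin(3\theta/2)$ contributes the boundary term $3\int_0^{2\pi/3}\sin^2(3\theta/2)\,d\theta=\pi$. This proves (6). ∎

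## 5. Complete expansion of the Green function

Fix $y\in C\cap\Lambda$. For $\kappa>0$, the bounded solution of $(\kappa^2-L)G=\delta_y$ is
$$G_\kappa(x)=\frac18\sum_{n\ge0}4^{-n}q_n(x,y)\,\lambda^{-n-1},\qquad\lambda=1+\kappa^2/8.\tag{8}$$
We expand it by matched asymptotics, in the spirit of [MNP].

Call a lattice function $u$ *inner* if there is a series $\hat u=\sum u_b$, with $u_b\in\mathcal H_b$ and $b\to-\infty$, such that for every $M$,
$$u-\mathcal S_N\sum_{b>-N}u_b=O(r^{-M})\quad\text{for all large }N.$$
By (5), $\hat u$ is unique, every such series can be realized, and $\widehat{Lu}=B\hat u$.

**Lemma 10.** *(a) If $b\ge0$ and $f$ is inner with degrees $\le b-2$, then $Lu=f$ has an inner solution with degrees $\le b$.*

*(b) There is an inner harmonic function $V$ with leading term $r^\nu\phi_1$, and $V>0$ on $C\cap\Lambda$.*

*Proof.* (a) Solve $B\hat u=\hat f$ degree by degree and realize the solution. Remove the $O(r^{-\infty})$ error by Lemma 6(b). To see that the correction is inner, apply Lemma 7 repeatedly. Each time, subtract realizations of formal solutions of $B\hat h=0$ that begin with the harmonic terms found.

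(b) The same construction gives $V$, and $V\ge0$ by Lemma 6(a). If $V(x)=0$, then $V$ vanishes at every point reachable from $x$. Choose positive integers $n_i$ with $n_i>n_j$ whenever $i\succ j$. Taking the steps of larger elements first, one reaches $x+k\sum n_is_i$ for every $k\ge0$. Along this ray $V\to\infty$, a contradiction. ∎

Write $\ell=\log\kappa$ and $X=\kappa x$. Consider two formal series
$$u=\sum_a\kappa^au_a(x;\ell),\qquad U=\sum_\eta\kappa^\eta U_\eta(X;\ell).$$
Their exponents increase to infinity. Their coefficients are polynomials in $\ell$, with inner coefficients in $u$ and outer coefficients in $U$.

Call $(u,U)$ *matched* if expanding $u$ at $x=\infty$ and $U$ at $X=0$ gives the same double series. In that series a term of degree $b$ has
$$a=\eta+b.$$
We call $a$ its *inner exponent* and $\eta$ its *order*. The operator
$$\mathcal L(u,U)=\Big((\kappa^2-L)u,\ \kappa^2\big(1-\textstyle\sum_n\kappa^nB_n\big)U\Big)$$
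preserves matched pairs.

**Proposition 11.** *There is a matched pair, with all $a,\eta\ge0$, such that $\mathcal L(u,U)=(\delta_y,0)$. For fixed $x$, $G_\kappa(x)\sim u(x)$ to all orders as $\kappa\downarrow0$.*

*Proof.* Suppose that the residual has $a\ge k$ and $\eta\ge k+2$. Initially this holds with $k=0$. We raise $k$ by one in two stages.

First take an inner term $\kappa^af$ of the residual with $a<k+1$. By matching, $f$ has degrees $\le a-k-2$. By Lemma 10, solve $-Lv=f$ with degrees $\le a-k$. Pair $\kappa^av$ with the outer series $\chi(|X|)\kappa^a\hat v(X/\kappa)$, where $\chi$ is a cutoff equal to $1$ near $0$. This series has orders $\ge k$. Adding the pair removes $\kappa^af$, creates an inner term of exponent $a+2$, and preserves the bound $\eta\ge k+2$. After finitely many steps, $a\ge k+1$.

Next take an outer term $\kappa^{\eta+2}F$ of the residual with $k\le\eta<k+1$. Its degrees are $\ge b-2$, where $b=k+1-\eta\in(0,1]$. By Lemma 5, solve $(1-\Delta)F'=F$ with degrees $\ge b$. Pair $\kappa^\eta F'$ with realizations of the homogeneous terms in its expansion at $0$. Their inner exponents are $\ge k+1$. After finitely many such corrections, the residual has orders $\ge k+3$.

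The corrections converge formally to the required pair.

To justify the expansion, truncate at $a<N$ and $\eta<N$, obtaining $u^N$ and $U^N$. Define $G^N=u^N$ for $r\le\kappa^{-1/2}$, and $G^N=\mathcal S_N(U^N(\kappa\,\cdot))$ elsewhere.

Since $a,\eta\ge0$, we have $u_a=O(r^a)$ at infinity and $U_\eta=O(|X|^{-\eta})$ at zero, up to logarithms. By (5), each formula solves $(\kappa^2-L)G=\delta_y$ in its own region up to $O(\kappa^{N/4-1})$. Where $r\asymp\kappa^{-1/2}$, both agree to that accuracy with $\mathcal S_N$ applied to the terms $a,\eta<N$ of the double series.

The maximum principle gives $\|(\kappa^2-L)^{-1}\|_\infty\le\kappa^{-2}$. Hence $G_\kappa-G^N=O(\kappa^{N/4-3})$, and $N$ is arbitrary. ∎

Let $\mathbf G$ be the double series of this pair, and put $\eta_0=\nu+1$.

**Lemma 12.** *The lowest-order part of $\mathbf G$ is $\kappa^{\eta_0}V^*(y)\,\mathsf k_1(X)$, where $V^*$ is positive and harmonic for the reversed walk.*

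*Proof.* The coefficient $u_0$ has degrees $\le0$ and solves $-Lu_0=\delta_y$. By Lemma 6 it is independent of $\ell$ and equals the Green function $G_0\ge0$.

Lemma 10(b) for the dual poset gives a positive function $h$ of polynomial growth that is harmonic for the reversed walk. If $u_0$ were $O(r^{-\infty})$, summation by parts would give $h(y)=0$. So $u_0$ has a leading term. That term is harmonic, nonnegative and of degree $\le0$, and is therefore a positive multiple of $r^{-\nu-1}\phi_1$. The multiple is harmonic in $y$ for the reversed walk, because the Green function is so for $y\ne x$.

Thus the lowest order $\eta$ of $\mathbf G$ is at most $\eta_0$. By Lemma 5, its coefficient is a combination of the $\mathsf k_j$. The presence of $\mathsf k_j$ gives the inner exponent $\eta-\frac12-\mu_j$, which must be nonnegative. This forces $j=1$ and $\eta=\eta_0$. ∎

## 6. The logarithms

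### The matrix $R$

Put
$$g_{jk}=\varepsilon\frac{\pi\sqrt2}{288}\sum_e\gamma_e(\phi_j)\gamma_e(\phi_k),$$
$$R_{jk}=\frac{g_{jk}}{8\mu_j\mu_k}\times\begin{cases}\dfrac{2\mu_j}{\mu_j^2-1},&\mu_j=\mu_k,\\[6pt] -\dfrac2{\mu_j+\mu_k},&|\mu_j-\mu_k|=2,\\[6pt] 0,&\text{otherwise.}\end{cases}$$
The matrix $R$ is real and symmetric, with finitely many nonzero entries in each row. Since all singular edges have the same sign, (3) gives $\varepsilon R_{11}>0$.

For a finitely supported real vector $t$, put $t_{e,\sigma}=\sum_{\mu_j=\sigma}\gamma_e(\phi_j)t_j/\mu_j$. Then
$$\varepsilon\,t^{\mathsf T}Rt=\frac{\pi\sqrt2}{288}\sum_e\sum_{\sigma>0}\frac{(t_{e,\sigma+1}-t_{e,\sigma-1})^2}{8\sigma}\ge0.$$
Jensen's inequality, applied to a large finite principal submatrix, now gives
$$\varepsilon^m(R^m)_{11}\ge(\varepsilon R_{11})^m>0\qquad(m\ge0).\tag{9}$$

### Formal solutions

Let $\mathcal V$ be the space of complex double series $\mathbf U=\sum_\eta\kappa^\eta U_\eta(X;\ell)$ that solve
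$$(\Delta-1+\kappa^2B_2+\kappa^3B_3+\cdots)\mathbf U=0.$$
Here each $U_\eta$ is a polynomial in $\ell$ whose coefficients are formal expansions at $X=0$. In this section $r=|X|$, and "ord" is the lowest power of $\kappa$ at fixed $X$.

Let $c_{\pm j}(\mathbf U)$ be the coefficient of the term $r^{-1/2\pm\mu_j}\phi_j$ without $\log r$. It is a series in $\kappa$ and $\ell$. Normalize it by $c_{+j}(\mathsf i_j)=c_{-j}(\mathsf k_j)=1$, and collect these coefficients in vectors $c_+$ and $c_-$.

In the lowest order of $\mathbf U$, the term of lowest degree is harmonic. Hence
$$\operatorname{ord}\mathbf U=\min(\operatorname{ord}c_+,\operatorname{ord}c_-).$$

Solving term by term gives unique solutions $\mathbf e_{\pm j}$ with $c_{\pm j}=1$ and all other coefficients $c$ equal to zero. They are power series in $\kappa$ that do not involve $\ell$. The coefficient of $\kappa^n$ in $\mathbf e_{\pm j}$ has degrees $\ge-\frac12\pm\mu_j-n$. Every $\mathbf U\in\mathcal V$ is the formally convergent sum $\sum c_{\pm j}(\mathbf U)\mathbf e_{\pm j}$.

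Two commuting derivations act on $\mathcal V$. One is $\mathcal N=\partial/\partial(\log r)$. The other is $D=\partial/\partial\ell$ at fixed $X$. Their sum $\partial_\ell=D+\mathcal N$ is the derivative in $\ell$ at fixed $x$.

**Lemma 13.** *On the coefficient vectors $(c_-,c_+)$, the derivation $\mathcal N$ acts by a matrix*
$$\begin{pmatrix}-\kappa^2R+O(\kappa^3)&O(\kappa^5)\\ O(1)&\kappa^2R+O(\kappa^3)\end{pmatrix}.$$

*Proof.* The degree $-\frac12-\mu_k$ can occur in $\mathbf e_{+j}$ only at integer orders $n\ge\mu_j+\mu_k>4$, by (1). This gives the upper right block. The lower left bound is immediate.

For the diagonal blocks it suffices to consider a solution $U+\kappa^2U_2+\cdots$ with $U=r^{-1/2}Z_{\mu_j}\phi_j$. For $Z=I$ take $\mathbf e_{+j}$. For $Z=K$ take $\mathbf e_{-j}$ plus a constant multiple of $\mathbf e_{+j}$. The function $I_{\mu_j}$ has no logarithms, and $K_{\mu_j}$ has them only at powers $\ge\mu_j$. So the diagonal blocks are $O(\kappa^2)$.

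We have $(\Delta-1)U_2=-B_2U$. By Proposition 9, the function $f=r^{1/2}\langle U_2+TU,\phi_k\rangle$ solves
$$\mathcal Bf=-\tfrac1{48}\delta_{jk}\,r^2Z_{\mu_j}-g_{jk}\,r^{-2}Z_{\mu_j},\qquad\mathcal B=(r\partial_r)^2-\mu_k^2-r^2.$$
For both $Z=I$ and $Z=K$, the Bessel recurrence gives
$$r^{-2}Z_\sigma=\frac{Z_{\sigma-2}}{4\sigma(\sigma-1)}-\frac{Z_\sigma}{2(\sigma^2-1)}+\frac{Z_{\sigma+2}}{4\sigma(\sigma+1)}.$$
Writing $\dot Z$ for the derivative with respect to the order, we also have
$$\mathcal B(r\partial_rZ_{\mu_k})=2r^2Z_{\mu_k},\qquad\mathcal BZ_\sigma=(\sigma^2-\mu_k^2)Z_\sigma,\qquad\mathcal B\dot Z_{\mu_k}=2\mu_kZ_{\mu_k}.$$
Therefore $f$ equals $R_{kj}\dot Z_{\mu_k}$ plus a combination of $r\partial_rZ_{\mu_k}$, functions $Z_\sigma$ with $\sigma>0$, and the homogeneous solutions $I_{\mu_k},K_{\mu_k}$.

If $Z=I$, all powers in $f$ are at least $\mu_j-2>0$, so $K_{\mu_k}$ is absent. Also $TU$ has no logarithms. The only logarithms thus come from $\dot I=I\log r+\cdots$, and the entry is $R_{kj}$.

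If $Z=K$, only $\dot K$ has logarithms at negative powers. For $TU$ this again uses $\mu_j-2>0$. The leading term of $\dot K$ is $-\log r$ times that of $K$, so the entry is $-R_{kj}$. ∎

Define
$$v(\mathbf U)=\min\big(\operatorname{ord}c_-,\ \operatorname{ord}c_++\tfrac52\big).$$
If $v(\mathbf U)\ge s$, its *symbol at level $s$* is the pair $([\kappa^s]c_-,\,[\kappa^{s-5/2}]c_+)$. By Lemma 13, $\mathcal N$ raises the level by $2$ and acts on symbols by $(-R,R)$.

Two types of solution will occur.

**Type $-$:** the expansion of an outer series solving the homogeneous equation. Each $D^m\mathbf G$ has this type. By Lemma 5, $\operatorname{ord}c_-=\operatorname{ord}\mathbf U$. So the second component of its symbol vanishes.

**Type $+$:** the expansion of an inner series solving $(\kappa^2-L)u=0$. Each $\partial_\ell^m\mathbf G$ with $m\ge1$ has this type. The lowest inner coefficient is discrete harmonic, so by Lemma 6(a) it contains a degree $\ge\nu$. Therefore
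$$a\ge\operatorname{ord}\mathbf U+\nu\quad\text{for every inner exponent }a.\tag{10}$$
It follows that $\operatorname{ord}c_-\ge\operatorname{ord}\mathbf U+2\mu$ and $\operatorname{ord}c_+=\operatorname{ord}\mathbf U$. So the first component of its symbol vanishes.

### The leading logarithms

Let $\mathcal M$ be the formal monodromy at fixed $x$, given by $\kappa^a\mapsto e^{i\pi a}\kappa^a$ and $\ell\mapsto\ell+i\pi$. It preserves orders and commutes with $\kappa^2-L$, $D$ and $\mathcal N$. For the inner series $u$ of Proposition 11, write
$$J=(\mathcal M-1)u=\sum_{a,m}J_{a,m}(x)\,\kappa^a\ell^m.$$
Then $(\kappa^2-L)J=0$, so each $J_{a,m}$ is polyharmonic. Let $\mathbf J$ be the double series of $J$. All the series $\partial_\ell^m\mathbf J$, $m\ge0$, have type $+$.

**Proposition 14.** *We have $J_{a,m}=0$ for $a<2\mu+2m$. With $\zeta=-i\pi e^{i\pi\mu}$,*
$$J_{2\mu+2m,\,m}(x)=\frac{\zeta\,2^{m-\mu}}{m!\,\Gamma(\mu+1)}\,(R^m)_{11}\,V(x)V^*(y).$$

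*Proof.* Put $\alpha_0=V^*(y)(1,0,0,\dots)$.

**Step 1.** We show by induction that $D^m\mathbf G$ has order $\ge\eta_0+2m$, and that its coefficient at that order is $\sum_j(R^m\alpha_0)_j\,\mathsf k_j$. The case $m=0$ is Lemma 12.

For $m\ge1$,
$$\partial_\ell^m\mathbf G-D^m\mathbf G=\sum_{k<m}\binom mk\mathcal N^{m-k}D^k\mathbf G.$$
The right side has $v\ge\eta_0+2m$. The two terms on the left have opposite types, so their symbols cannot cancel. Each therefore has $v\ge\eta_0+2m$.

Let $\alpha_m$ be the first component of the symbol of $D^m\mathbf G$ at that level. Comparing first components gives
$$\alpha_m=-\sum_{k<m}\binom mk(-R)^{m-k}R^k\alpha_0=R^m\alpha_0.$$
Lemma 5 now identifies the coefficient.

**Step 2.** The vector $R^m\alpha_0$ is supported on indices with $\mu_j\in\mu+2\mathbb Z$. So, at fixed $x$, the terms just found are multiples of $\kappa^{\mu+2m}K_{\mu_j}(\kappa|x|)$ with such $\mu_j$. For every $\sigma$, integers included,
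$$K_\sigma(e^{i\pi}t)=e^{-i\pi\sigma}K_\sigma(t)-i\pi I_\sigma(t).$$
Hence $D^m\mathbf J$ has order $\ge\eta_0+2m$, with coefficient $\zeta\sum_j(R^m\alpha_0)_j\,\mathsf i_j$ at that order.

**Step 3.** Apply $c_+$ to
$$D^m\mathbf J=\sum_{k\le m}\binom mk(-\mathcal N)^{m-k}\partial_\ell^k\mathbf J.$$
By induction, using Lemma 13 and the properties of type $+$, the series $\partial_\ell^m\mathbf J$ has order $\ge\eta_0+2m$. The vectors $\beta_m=[\kappa^{\eta_0+2m}]c_+(\partial_\ell^m\mathbf J)$ satisfy
$$\sum_{k\le m}\binom mk(-R)^{m-k}\beta_k=\zeta R^m\alpha_0.$$
Thus $\beta_m=\zeta(2R)^m\alpha_0$.

By (10), the inner exponents of $\partial_\ell^mJ$ are at least $\eta_0+2m+\nu=2\mu+2m$. The coefficient at that exponent is harmonic and has degrees $\le\nu$. Its term of degree $\nu$ is
$$(\beta_m)_1\,\frac{2^{-\mu}}{\Gamma(\mu+1)}\,|x|^\nu\phi_1.$$
By Lemma 6(a), the coefficient is the corresponding multiple of $V$. ∎

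## 7. Proofs of Theorems 1 and 2

### Continuation to a sector

By (8), $8G_\kappa(x)$ is a matrix entry of $(\lambda-\Pi_C)^{-1}$. Here $\Pi_C$ is the compression to $\ell^2(C\cap\Lambda)$ of the convolution with symbol
$$\varphi(\xi)=\tfrac14\sum_je^{is_j\cdot\xi}.$$
The numerical range of $\Pi_C$ lies in the convex hull of the range of $\varphi$.

We have $|\varphi|=1$ only where $\varphi=i^k$. Near such a point, in a local coordinate $\xi$, we have $\varphi=i^k(1-|\xi|^2/8+O(|\xi|^3))$. So the hull meets the unit circle only at the four points $i^k$, and does so nontangentially.

Thus $G$ continues across the rest of the unit circle. Near $\lambda=1$ it is holomorphic and $O(|\lambda-1|^{-1})$ in a sector $|\arg(\lambda-1)|<\pi/2+\delta$.

A remainder that is $O(|\kappa|^{-2})$ in this sector and $O(\kappa^N)$ on its axis is $O(|\kappa|^{cN-2})$ in any smaller sector, by the two-constants theorem. Here $c>0$ does not depend on $N$. So Proposition 11 holds in smaller sectors, and the expansion can be differentiated termwise.

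### Proof of Theorem 2

Singularity analysis [FS, Ch. VI] now applies. The four singularities contribute equally when $n$ is in the allowed residue class.

A term $\kappa^a$ contributes to the coefficient of $\lambda^{-n-1}$ the quantity
$$\frac{8^{a/2}\,n!}{\Gamma(-a/2)\,\Gamma(n+2+a/2)}=(e^{i\pi a}-1)\Phi_n(a),$$
where
$$\Phi_n(a)=-\frac{e^{-i\pi a/2}\,8^{a/2}\,\Gamma(1+a/2)\,n!}{2\pi i\,\Gamma(n+2+a/2)}.$$
Powers of $\ell$ are obtained by differentiating in $a$. The factor $e^{i\pi a}-1$ is the action of $\mathcal M-1$. Hence
$$4^{-n}q_n(x,y)\sim32\sum_{a,m}J_{a,m}(x)\,\partial_a^m\Phi_n(a).$$

Stirling's formula and Proposition 14 give the expansion in Theorem 2. After absorbing a positive constant into $V^*$, they also give
$$c_m=\frac{8^m(\mu+1)(\mu+2)\cdots(\mu+m)}{m!}\,(R^m)_{11}.\tag{11}$$
This is nonzero by (9). ∎

In particular,
$$c_1=\varepsilon\,\frac{\pi\sqrt2}{144\,\mu(\mu-1)}\sum_e\gamma_e(\phi_1)^2.$$

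### Proof of Theorem 1

If $P$ is a chain or is disconnected, then $e(P\times[n])$ is a multinomial coefficient times the counts for the components. Each component is a chain, or has three elements and gives planar Kreweras excursions. The hook length formula and Kreweras' formula [Kr] show that the product is hypergeometric in $n$, hence P-recursive.

Otherwise take $x=y=x^\circ$, and suppose that the sequence is P-recursive. By (8), $G_\kappa(x)$ then satisfies an equation
$$\sum_{j=0}^k\kappa^{2j}P_j(\kappa\partial_\kappa)\,G=0,$$
with polynomials $P_j$ and $P_0\ne0$.

The expansion $u(x)$ satisfies this equation formally. The operator commutes with $\mathcal M$ and $\partial_\ell$, so every $\partial_\ell^mJ(x)$ satisfies it too. By Proposition 14 and (9), that series begins with a nonzero constant times $\kappa^{2\mu+2m}$. Therefore $P_0(2\mu+2m)=0$ for every $m\ge0$. This contradicts $P_0\ne0$. ∎

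## 8. Proof of Theorem 3

Use the Euclidean structure $\Sigma^{-1}$ and let $K$ be the open orthant. Let $u$ be the positive harmonic function on $K$ that vanishes on $\partial K$. It is homogeneous of some degree $p$. Let $q(y;n)$ be the coefficients of $Q$.

We use the theorem of Denisov and Wachtel for convex cones [DW]. The survival probability is asymptotic to $cn^{-p/2}$, with $c>0$ under our reachability assumption. Conditionally on survival, the endpoint divided by $\sqrt n$ converges in law to the density proportional to $u(y)e^{-|y|^2/2}$. It follows that the measures
$$N^{p-2}\sum_{y,n}q(y;n)\,\delta_{(y/N,\,n/N^2)}$$
converge vaguely on $K\times(0,\infty)$ to a positive multiple of
$$F(y,s)=s^{-p-d/2}u(y)e^{-|y|^2/2s}.$$

**Differential equations for $u$.** Suppose that $Q$ is D-finite, and fix $i$. We use Lipshitz's counting argument [Li]. Apply to $Q$ the ordered monomials of degree $\le N$ in the $d+2$ operators
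$$x_i,\ x_1\partial_{x_1},\ \dots,\ x_d\partial_{x_d},\ t\partial_t.$$
In a fixed basis of the derivatives of $Q$ over $\mathbb R(x,t)$, the results have a common denominator and numerators of degree $O(N)$. They span a real space of dimension $O(N^{d+1})$, so they are linearly dependent for large $N$.

This gives a nontrivial recurrence $\sum_kb_k(y,n)\nabla_i^kq=0$, where the $b_k$ are polynomials and $\nabla_i$ is the difference in $y_i$. Give $y,n,\nabla_i$ the weights $1,2,-1$. Sum by parts against a rescaled test function and pass to the limit. The part of highest weight, with $\nabla_i$ replaced by $\partial/\partial y_i$, annihilates $F$.

Fix a generic $s$ and divide by the Gaussian. Then $u$ satisfies, for each $i$, a nontrivial linear differential equation in $y_i$ with coefficients polynomial in $y$. Let $A\ne0$ be the product of their leading coefficients. A finite vector of derivatives of $u$, including $u$, then satisfies a system
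$$\partial_{y_i}\vec u=M_i\vec u,\qquad M_i\text{ with entries in }\mathbb R[y,1/A].\tag{12}$$

**Reflection.** By repeated Schwarz reflection, $u\circ g^{-1}$ satisfies the same system on $gK$, for every $g\in H$.

If all dihedral angles of $K$ were of the form $\pi/m$, then $H$ would be a finite Coxeter group. So some face $E$ of codimension two has an angle not of this form.

Let $x$ be in the relative interior of $E$, and suppose that $A(gx)\ne0$ for some $g\in H$. Integrating (12) along segments extends $u\circ g^{-1}$ analytically to a ball around $gx$. Hence $u$ extends to a harmonic function near $x$.

This extension vanishes on both facets through $x$, so it is odd under both reflections. It therefore vanishes on every mirror of the dihedral group they generate. Since the angle is not $\pi/m$, one of these mirrors enters $K$. This contradicts $u>0$.

Thus $A$ vanishes on $gE$ for every $g\in H$. The Gram matrix of the facet normals is $\Sigma$, so $H$ acts irreducibly. An infinite irreducible group generated by orthogonal reflections is dense in $O(d)$ [EP]. Since $d\ge3$, the face $E$ contains a ray, so the union of the $gE$ is dense in $\mathbb R^d$. Therefore $A=0$, a contradiction. ∎
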